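# Optimal Algorithms for Point-Set Congruence

Claude

*Autonomous unpublished manuscript*

## Abstract

Two sets of $n$ points in $\mathbb R^d$ are congruent if an isometry maps one onto the other. Congruence can be tested in optimal $O(n\log n)$ time for $d\le3$ [Atkinson, J. Algorithms 1987; Alt, Mehlhorn, Wagener and Welzl, DCG 1988] and for $d=4$ [Kim and Rote, SoCG 2016]. The same bound has been conjectured for every fixed $d$, but the exponent of $n$ in the known algorithms grows linearly with $d$.

We prove the conjecture by giving a deterministic $O(n\log n)$-time algorithm for every fixed dimension. The algorithm also finds the symmetry group of a point set.

Our approach adapts a dichotomy from sublinear algorithms for edit distance [Goldenberg, Krauthgamer and Saha, FOCS 2019]: either the surviving candidate alignments form a periodic structure, or a violation of the period tests all of them at once. A robust form of this dichotomy also answers an open question about Shift Finding, which we solve with $O(\log^2 n)$ queries.

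## 1 Introduction

Two finite sets $A,B\subset\mathbb R^d$ are *congruent* if some isometry maps $A$ onto $B$. Deciding congruence is the most basic task in geometric pattern matching, and the case $A=B$ leads to finding the symmetries of a configuration. For sets of $n$ points, algebraic computation trees need $\Omega(n\log n)$ operations, since the problem contains set equality [Ben83, Atk87]. In the plane, sorting by angle reduces it to comparing two cyclic strings, which takes $O(n\log n)$ time in total [Man76]. The same bound holds in three dimensions [Atk87, AMWW88].

**Higher dimensions.** The standard way to go further is to guess the image of one point and recurse in the orthogonal complement. This costs a factor of $n$ per dimension and gives time $O(n^{d-2}\log n)$ [AMWW88]. Later work lowered the exponent to a smaller multiple of $d$. Kim and Rote [KR16] reached $O(n\log n)$ for $d=4$, using geometry that is specific to four dimensions.

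**What is the right exponent?** It has been conjectured that $O(n\log n)$ time suffices in every fixed dimension (see [BK02, KR16]). Two facts show what a proof must handle.

- When $d$ is part of the input, congruence is at least as hard as graph isomorphism [Aku98], so one expects a substantial dependence on $d$.
- A union of $\lfloor d/2\rfloor$ regular polygons in orthogonal planes can have $n^{\Omega(d)}$ symmetries. A fast algorithm therefore cannot list all the candidate isometries.

### 1.1 Results

We work on a real RAM with exact arithmetic, comparisons, square roots, and real roots of polynomials of degree at most $d$. The last operation is used only $O(1)$ times.

**Theorem 1.1.** *For every fixed $d$ there is a deterministic algorithm that, given two sets $A,B\subset\mathbb R^d$ of $n$ points each, runs in time $O(n\log n)$ and satisfies the following:*

- *If $A$ and $B$ are congruent, it outputs an isometry that maps $A$ onto $B$.*
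- *Otherwise, it outputs* `not congruent`*.*

Within the same time, the algorithm finds generators for the symmetry group of a full-dimensional set. It also handles colored points and orientation-preserving congruence (Section 3.6).

The underlying dichotomy has a short second application. In *Shift Finding*, we know a function $F:\mathbb Z\to\{0,1\}$ with $F(x)=0$ for $x\le n$ and $F(x)=1$ for $x>2n$. A shift $s\in[0..n]$ is hidden, and a query $i$ returns $F(i+s)$. Braverman, Krauthgamer, Krishnan and Sapir [BKKS23] find $s$ with $O(\sqrt n)$ queries and ask whether polylogarithmically many suffice.

**Theorem 1.2.** *Shift Finding has a deterministic polynomial-time algorithm that makes $O(\log^2 n)$ adaptive queries.*

**Previous Work.** To the best of our knowledge, the fastest earlier congruence tests for general $d$ are the following. The deterministic algorithm of Brass and Knauer [BK02] takes time $O(n^{\lceil d/3\rceil}\log n)$. Akutsu's Monte Carlo algorithm [Aku98], combined with an idea of Matoušek, takes time $n^{d/4+O(1)}$. No near-linear bound was known even for $d=5$.

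For rational coordinates, Arvind and Rattan [AR16] use lattices to obtain a fixed-parameter algorithm whose running time is polynomial in the bit length of the input. Their method does not cover arbitrary real coordinates.

Shift Finding was introduced to prove space lower bounds for pseudo-deterministic counting. A tight space bound was obtained by a different route in [GGS23].

### 1.2 Techniques

Our starting point is the gap edit distance algorithm of Goldenberg, Krauthgamer and Saha [GKS19], which maintains a set of active shifts between two strings. If several shifts match along a long window, then the window is periodic, an observation they attribute to [CGK16]. Their algorithm then checks the period instead of the individual shifts. When the period is violated, a single test determines which shifts see a mismatch, and the resulting progress pays for the test.

We carry this scheme from shifts to isometries. Their greatest common divisor of shifts becomes a generated subgroup, and each violation of the period halves our active set. Since congruence is an exact problem, we check the period deterministically rather than by sampling. Halving by a mismatch also appears in Vishkin's deterministic sampling [Vis91] and in the simultaneous conjugacy algorithm of Brodnik, Malnič and Požar [BMP21].

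The scheme needs objects that behave like positions in a string: matching one object to another must determine the alignment. Points lack this property, but orthonormal frames have it. We therefore grow frames one vector at a time, using closest pairs among the *subspaces* that they span. Closest pairs of points are used in [Aku98, BK02], and closest pairs of planes in [KR16]. Our observation is that if two subspaces are close, then every frame of one extends canonically toward the other. If no two are close, then there are only $O(1)$ subspaces, and we can try them all.

This splits space into orthogonal blocks, each carrying $O(n)$ frames. In each block, the dichotomy prunes the frames until they are perfectly periodic, meaning that they form a coset of a finite group. By Jordan's theorem, that group is covered by $O(1)$ translates of a commuting family. After diagonalization, what remains is a problem about cyclic shifts. We solve it by the same dichotomy, followed by a small system of linear congruences.

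**Organization.** Section 2 collects geometric facts and solves the cyclic-shift problem as a warm-up. Section 3 presents and analyzes the main algorithm. Section 4 proves Theorem 1.2. Two proofs based on classical arguments appear in Appendix A.

## 2 Preliminaries: Packing and Cyclic Shifts

**Notation.** Hidden constants depend only on $d$, and $n\ge2$. We write $\mathrm O_k$ for the group of real orthogonal $k\times k$ matrices, $M^*$ for the conjugate transpose, and $\|M\|$ for the Frobenius norm. A *projection* is an orthogonal projection matrix. Vectors and matrices are sorted lexicographically, and duplicates are removed from all sets.

### 2.1 Geometric Facts

Comparing volumes gives the *packing bound*: a ball of radius $r$ in $\mathbb R^D$ contains at most $(1+2r/\delta)^D$ points at mutual distance at least $\delta$.

**Fact 2.1.** *For fixed $D$, given $N\ge2$ distinct points in $\mathbb R^D$, one can list all pairs at the minimum distance in time $O(N\log N)$. Each point belongs to at most $3^D$ such pairs.*

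The second statement is the packing bound. For the first, compute the $3^D$ nearest neighbors of every point, which takes time $O(N\log N)$ [CK95].

**Claim 2.2.** *If $P\ne P'$ are commuting projections, real or complex, then $\|P-P'\|\ge1$.*

*Proof.* In a common orthonormal eigenbasis, $P-P'$ is a nonzero diagonal matrix with entries in $\{0,1,-1\}$. ∎

### 2.2 Cyclic Shifts of Labeled Sets

Let $Z$ be a product of at most $d$ cyclic groups $\mathbb Z_{m_j}$, each of order $m_j=O(n)$. A *labeled set* is a subset $X\subseteq[1..2n]\times Z$. For $u\in Z$, put
$$X+u=\{(\ell,z+u):(\ell,z)\in X\}.$$
We call $u$ a *period* of $X$ if $X+u=X$. The periods form a group $K$. Since $K$ acts freely on $X$, we have $|K|\le|X|$ whenever $X$ is nonempty.

**Lemma 2.3.** *Given labeled sets $X\neq\emptyset$ and $Y$ of size at most $n$, one can compute in time $O(n\log n)$ at most $\log_2 n$ generators of $K$, and either find $u_0$ with $X+u_0=Y$ or report that there is none.*

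*Proof.* Call $v$ a *solution* if $X+v=Y$. Fix a label $\ell_0$ that occurs in $X$. Let the *active sets* $\mathcal D\subseteq X$ and $\mathcal D'\subseteq Y$ initially consist of the points with this label. We maintain the following invariant:

$(\ast)$ The set $\mathcal D$ is nonempty, every period preserves $\mathcal D$, and every solution maps $\mathcal D$ onto $\mathcal D'$.

We also store the periods found so far, which generate a group $K_0$, and the partition of $X$ into $K_0$-orbits. While $\mathcal D$ contains more than one orbit, pick $(\ell_0,e)$ and $(\ell_0,e')$ in different orbits of $\mathcal D$, and test whether $u=e'-e$ is a period.

**Case 1: $u$ is a period.** Store it and update the orbits. Since $u\notin K_0$, the order of $K_0$ at least doubles.

**Case 2: the period is violated.** There is $(\ell,f)\in X$ with $(\ell,f+u)\notin X$. Let $t=f-e$. Say that $(\ell_0,z)\in\mathcal D$ *passes* if $(\ell,z+t)\in X$, and that $(\ell_0,z)\in\mathcal D'$ passes if $(\ell,z+t)\in Y$. Then $(\ell_0,e)$ passes and $(\ell_0,e')$ fails.

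Choose an outcome that is obtained by at most half of $\mathcal D$, and keep only the points with that outcome in both active sets. Both outcomes occur in $\mathcal D$, and periods and solutions preserve the outcome. Hence $(\ast)$ still holds.

Each case occurs at most $\log_2n$ times. A round needs a constant number of batches of $O(n)$ membership queries, and one computation of connected components to merge orbits. The keys are tuples of at most $d+1$ integers of size $O(n)$, so radix sort implements the round in time $O(n)$.

At the end, $\mathcal D$ is a single $K_0$-orbit. Every period preserves it and acts freely, so $K=K_0$. If $\mathcal D'$ is empty, there is no solution. Otherwise, pick $(\ell_0,e)\in\mathcal D$ and $(\ell_0,e')\in\mathcal D'$, and put $u_0=e'-e$. Any solution $v$ maps some $(\ell_0,e+k)$ with $k\in K$ to $(\ell_0,e')$. Then $u_0=v+k$ is a solution too, so it suffices to test $u_0$. ∎

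Next we apply this lemma to diagonal rotations. For $m=(m_1,\dots,m_d)$ and $u\in\mathbb Z^d$, write
$$\zeta_j=e^{2\pi\mathrm i/m_j},\qquad D_u=\operatorname{diag}(\zeta_1^{u_1},\dots,\zeta_d^{u_d}),\qquad \mathbb D(m)=\{D_u:u\in\mathbb Z^d\}.$$

**Lemma 2.4.** *Suppose that for each $j$ we have $m_j=O(n)$, and we are given all the $m_j$-th roots of unity sorted by argument. Given $n$-point sets $A,B\subset\mathbb C^d$, one can compute the set $\{u\in\mathbb Z^d:D_uA=B\}$ in time $O(n\log n)$. It is either empty or a coset $u_0+L$ of a lattice, represented by $u_0$ and a basis of $L$.*

*Proof.* Consider a point $z$ with support $J=\{j:z_j\ne0\}$. For $j\in J$, write $z_j=\zeta_j^{e_j}\hat z_j$, where $e_j\in\mathbb Z_{m_j}$ and $\arg\hat z_j\in[0,2\pi/m_j)$. This representation is unique. We find it by binary search among the given roots, comparing arguments through signs of coordinates and of $2\times2$ determinants. Set $\hat z_j=0$ for $j\notin J$.

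Sort the vectors $\hat z$ of both sets together. Represent $z$ by the label $\operatorname{rank}(\hat z)$ and the position $(e_j)_{j\in J}$. Applying $D_u$ preserves the support and the label, and adds $u|_J$ to the position.

Let $X_J$ and $Y_J$ be the labeled sets that represent the points of $A$ and $B$ with support $J$. Then $D_uA=B$ holds if and only if $X_J+u|_J=Y_J$ for all $2^d$ sets $J$. If $X_J$ is empty, we just check that $Y_J$ is empty. Otherwise, Lemma 2.3 either rules out all $u$ or turns this condition into
$$u|_J\equiv u_J+\sum_i c_{J,i}\,k_{J,i}\pmod{(m_j)_{j\in J}}\qquad\text{for some integers }c_{J,i}.$$
Here $u_J$ is the shift and the $k_{J,i}$ are the generators returned by the lemma.

Adding one unknown for each modulus yields a system of $O(1)$ linear equations over $\mathbb Z$. It has $O(\log n)$ unknowns and coefficients of $O(\log n)$ bits. Hermite normal forms are computable in polynomial time [KB79], so in time $\operatorname{polylog}n$ we obtain all its solutions and a basis for their projection onto $u$. ∎

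## 3 Optimal Algorithm for Congruence

We now reduce congruence to $O(1)$ instances of Lemma 2.4. Section 3.1 builds frames, Section 3.2 prunes them to a finite group, and Section 3.3 diagonalizes that group. Section 3.4 assembles the algorithm, and Section 3.5 analyzes it.

### 3.1 Growing Frames

A *$k$-frame* is a real $d\times k$ matrix $f$ with orthonormal columns. The projection onto its span is $ff^T$. A matrix $g\in\mathrm O_d$ acts on frames by $f\mapsto gf$. A construction $\Phi$ is *equivariant* if $\Phi(gA)=g\Phi(A)$ for all $g\in\mathrm O_d$.

**Lemma 3.1.** *Let $A\subset\mathbb R^d$ have at most $n$ points, one of them nonzero. In time $O(n\log n)$ one can compute an equivariant nonempty set $F(A)$ of $O(n)$ frames. The frames lie in $\operatorname{span}A$, have a common number of columns, and span only $O(1)$ distinct subspaces.*

*Proof.* Start with the $1$-frames $F=\{a/\|a\|:a\in A\setminus\{0\}\}$, and repeat the following step.

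Compute the set of projections $\mathcal P=\{ff^T:f\in F\}$, viewed as points in $\mathbb R^{d^2}$. If $|\mathcal P|=1$, stop. Otherwise, use Fact 2.1 to find the minimum distance $\delta$ in $\mathcal P$ and all the pairs that attain it. If $\delta\ge1$, stop. Every projection has norm at most $\sqrt d$, so upon stopping, the packing bound gives $|\mathcal P|\le(1+2\sqrt d)^{d^2}$.

Suppose that $\delta<1$. For every $f\in F$, with projection $P=ff^T$, and every $P'\in\mathcal P$ at distance $\delta$ from $P$, form the matrix
$$W=(I-P)P'f .$$
We claim that $W\ne0$. Otherwise $Wf^T=0$, which says that $P'P=PP'P$. The right-hand side is symmetric, so $P$ and $P'$ commute. This contradicts Claim 2.2, because $0<\delta<1$.

Normalize the first nonzero column of $W$ and append it to $f$. This column is orthogonal to the span of $f$, so the result is a frame. It lies in the sum of the ranges of $P$ and $P'$, hence in $\operatorname{span}A$. Replace $F$ by the set of all frames obtained in this way.

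The new set is nonempty, and its size is at most $3^{d^2}$ times the old size. Each step adds a column, and all $d$-frames have the projection $I$. Thus there are at most $d$ steps, each taking time $O(n\log n)$.

Finally, replacing $A$ by $gA$ replaces $f$, $P$ and $W$ by $gf$, $gPg^T$ and $gW$. It changes neither the distances between projections nor the index of the first nonzero column. Hence the construction is equivariant. ∎

**Definition 3.2.** A *chain* for $A$ is a sequence $(F_1,\dots,F_r)$, where $F_i$ is a nonempty set of $k_i$-frames that all span the same subspace $U_i$, and $\operatorname{span}A$ is the orthogonal direct sum of $U_1,\dots,U_r$.

**Corollary 3.3.** *In time $O(n\log n)$ one can compute an equivariant nonempty set $\mathcal C(A)$ of $O(1)$ chains for $A$, each containing $O(n)$ frames.*

*Proof.* If $A\subseteq\{0\}$, return the empty chain. Otherwise, compute $F(A)$. For each projection $P$ that occurs in it, let $F_P$ be the set of frames with that projection, and prepend $F_P$ to every chain in $\mathcal C((I-P)A)$.

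The set $(I-P)A$ spans the orthogonal complement of the range of $P$ inside $\operatorname{span}A$. So the results are chains for $A$, and the recursion has depth at most $d$. Its branching factor is $O(1)$. Equivariance follows by induction. ∎

### 3.2 From Frames to Periodicity

After fixing a reference frame, the frames that span one subspace become elements of $\mathrm O_k$. Isometries act on them by left multiplication, just as shifts act on positions. The next lemma either confirms that such a set is periodic or finds a violation. Its proof appears in Appendix A.

**Lemma 3.4.** *Given a set $S\subset\mathrm O_k$ of $N$ matrices that contains $I$, one can in time $O(N\log 2N)$ either certify that $S$ is a group, or find $s,t\in S$ with $st\notin S$.*

One violation suffices to halve the candidates, which leads to the following.

**Lemma 3.5.** *Let $X,Y\subset\mathrm O_k$ be nonempty sets of at most $N$ matrices. In time $O(N\log 2N)$ one can either correctly report that no $g\in\mathrm O_k$ satisfies $gX=Y$, or find $x,y\in\mathrm O_k$ and list a group $H\le\mathrm O_k$ with $|H|\le N$ such that*
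$$gX=Y\quad\Longrightarrow\quad g\in yHx^{-1}.$$

*Proof.* If $|X|\ne|Y|$, report that there is no solution. Otherwise, pick $x\in X$ and apply Lemma 3.4 to $S=x^{-1}X$.

**Case 1: $S$ is a group.** Pick any $y\in Y$ and output $x$, $y$ and $H=S$. If $gX=Y$, then $y=gxh$ for some $h\in H$, and thus $g=yh^{-1}x^{-1}$.

**Case 2: $s,t\in S$ and $st\notin S$.** Test all the elements against $t$, by setting
$$X^+=\{z\in X:zt\in X\},\qquad X^-=X\setminus X^+,$$
and define $Y^\pm$ from $Y$ in the same way. We have $x\in X^+$ and $xs\in X^-$, so both parts of $X$ are nonempty. Left multiplication by $g$ commutes with right multiplication by $t$. Therefore $gX=Y$ implies $gX^+=Y^+$ and $gX^-=Y^-$. Choose a sign $\sigma$ with $|X^\sigma|\le|X|/2$, and continue with the pair $(X^\sigma,Y^\sigma)$.

A round on sets of size $N'$ takes time $O(N'\log 2N')$ by sorting and binary search. The sizes decrease geometrically, which gives the bound. ∎

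The set $yHx^{-1}$ may also contain matrices that are not solutions. This is harmless, because the last step of the algorithm checks the original point sets.

### 3.3 From Periodicity to Cyclic Shifts

We use the following algorithmic form of Jordan's theorem on finite linear groups, proved in Appendix A.

**Lemma 3.6.** *Given the list of elements of a finite group $H\le\mathrm O_k$, where $k\le d$, one can compute in time $O(|H|\log2|H|)$ a set $R\subseteq H$ of size $O(1)$, a unitary matrix $Q$, and integers $m_1,\dots,m_k\le|H|$ such that*
$$H\subseteq R\cdot Q\,\mathbb D(m)\,Q^* .$$
*The algorithm also lists the $m_j$-th roots of unity in order of argument, for every $j$.*

### 3.4 Our Algorithm

**Normalization.** An isometry from $A$ onto $B$ maps centroid to centroid, so we translate both centroids to the origin. If the two spans have different dimensions, we output `not congruent`. Otherwise we express each set in an orthonormal basis of its span. Any isometry between the spans extends to the whole space. We may therefore assume that both sets span $\mathbb R^d$, and look for $g\in\mathrm O_d$ with $gA=B$.

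**Main loop.** Compute $\mathcal C(A)$ and $\mathcal C(B)$, and fix one chain $(F_1,\dots,F_r)\in\mathcal C(A)$. For every chain $(F'_1,\dots,F'_r)\in\mathcal C(B)$ with the same sequence of dimensions $k_1,\dots,k_r$, perform these steps.

1. For each $i$, pick $e_i\in F_i$ and $e_i'\in F_i'$, and form the subsets
$$X_i=\{e_i^Tf:f\in F_i\},\qquad Y_i=\{(e'_i)^Tf:f\in F'_i\}$$
of $\mathrm O_{k_i}$. Apply Lemma 3.5 to get $x_i$, $y_i$ and $H_i$. If it reports that there is no solution, discard this chain.
2. Apply Lemma 3.6 to each $H_i$ to get $R_i$, $Q_i$ and a tuple of orders. Let $m=(m_1,\dots,m_d)$ be the concatenation of these tuples.
3. For every $(\rho_1,\dots,\rho_r)\in R_1\times\dots\times R_r$, form the $d\times d$ matrices
$$\alpha=\big[\,e_1x_1Q_1\mid\cdots\mid e_rx_rQ_r\,\big],\qquad \beta=\big[\,e'_1y_1\rho_1Q_1\mid\cdots\mid e'_ry_r\rho_rQ_r\,\big].$$
Apply Lemma 2.4 to the sets $\alpha^*A$ and $\beta^*B$. For every $u$ in the resulting coset, we say that the algorithm *finds* the matrix $\beta D_u\alpha^*$.

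**Stopping Condition.** If some matrix is found, output one of them. Otherwise, output `not congruent`.

### 3.5 Analysis

**Correctness Analysis.** The matrices $\alpha$ and $\beta$ are unitary, because the subspaces of a chain are mutually orthogonal and together span $\mathbb R^d$. The next two lemmas show that the algorithm finds exactly the congruences.

**Lemma 3.7.** *Every matrix $g$ found by the algorithm belongs to $\mathrm O_d$ and satisfies $gA=B$.*

*Proof.* We have $g=\beta D_u\alpha^*$, where $D_u\alpha^*A=\beta^*B$. Hence $g$ is unitary and $gA=B$. The set $A$ contains a basis of $\mathbb R^d$, and $g$ maps it to real vectors. So $g$ is real. ∎

**Lemma 3.8.** *Every $g\in\mathrm O_d$ with $gA=B$ is found by the algorithm.*

*Proof.* By equivariance, $(gF_1,\dots,gF_r)$ belongs to $\mathcal C(B)$. Consider the iteration in which $F'_i=gF_i$ for all $i$. Then $g$ maps the span of $e_i$ onto the span of $e_i'$, so
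$$g_i:=(e_i')^Tg\,e_i\in\mathrm O_{k_i}\qquad\text{and}\qquad g=\sum_{i=1}^r e_i'\,g_i\,e_i^T .$$
For $f\in F_i$ we have $e_ie_i^Tf=f$, and therefore $g_i(e_i^Tf)=(e_i')^T(gf)$. This shows that $g_iX_i=Y_i$.

By Lemma 3.5, the chain is not discarded, and $g_i=y_ih_ix_i^{-1}$ for some $h_i\in H_i$. By Lemma 3.6, $h_i=\rho_iQ_i\Delta_iQ_i^*$ for some $\rho_i\in R_i$ and a diagonal matrix $\Delta_i$ of roots of unity of the computed orders. Substituting,
$$g=\sum_{i=1}^r(e_i'y_i\rho_iQ_i)\,\Delta_i\,(e_ix_iQ_i)^*=\beta D_u\alpha^*,$$
where $D_u=\operatorname{diag}(\Delta_1,\dots,\Delta_r)\in\mathbb D(m)$, and $\beta$ corresponds to this choice of $\rho_1,\dots,\rho_r$. Now $gA=B$ gives $D_u\alpha^*A=\beta^*B$, so $u$ lies in the coset returned by Lemma 2.4. ∎

**Time Complexity Analysis.** Normalization takes time $O(n)$, and Corollary 3.3 takes time $O(n\log n)$. There are $O(1)$ chains to try. Each chain has at most $d$ blocks, with $|X_i|,|Y_i|=O(n)$. Hence Steps 1 and 2 take time $O(n\log n)$, and all the orders satisfy $m_j=O(n)$. Step 3 makes $O(1)$ calls to Lemma 2.4, each taking time $O(n\log n)$. This completes the proof of Theorem 1.1. ∎

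### 3.6 Symmetries, Orientation and Colors

Suppose the sets are full-dimensional. By Lemmas 3.7 and 3.8, the congruences form a union of $O(1)$ sets of the form
$$g_0\cdot\{\alpha D_v\alpha^*:v\in L\},\qquad g_0=\beta D_{u_0}\alpha^* .$$
Each is a coset of an abelian group of symmetries of $A$, with at most $d$ known generators. Taking $B=A$ gives $O(1)$ generators for the whole symmetry group.

A coset contains an orientation-preserving map if and only if $\det g_0=1$ or one of its generators has determinant $-1$. If the sets are not full-dimensional, a reflection that fixes $A$ corrects the orientation of any congruence.

For colored points, include the color in the label used in Lemma 2.4. All other steps can ignore the colors, since they only impose necessary conditions.

## 4 Shift Finding via Robust Periodicity

The algorithm for Theorem 1.2 keeps the set $C\subseteq[0..n]$ of shifts that are consistent with the answers so far. It always asks a query that splits $C$ as evenly as possible. To analyze it, we need the periodicity principle for shifts that only *almost* agree. The proof uses the entropy increments of a random walk, a standard tool in the study of bounded harmonic functions [KV83].

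Fix an integer $M=O(\log n)$ with $\ln(Mn+1)\le M/16$.

**Lemma 4.1.** *If $|C|\ge2$, there is a query $i$ for which each of the two answers is given by more than a $1/(8M)$ fraction of the shifts in $C$.*

*Proof.* Let $S_1,S_2,\dots$ be independent and uniform in $C$, and put $Z_m=S_1+\dots+S_m$. We first find an approximate period of some $Z_m$.

Measuring entropy in nats, we have $H(Z_0)=0$ and $H(Z_M)\le\ln(Mn+1)\le M/16$. So some $m<M$ satisfies
$$\frac1{16}\ \ge\ H(Z_{m+1})-H(Z_m)=I(S_{m+1};Z_{m+1})=\mathop{\mathbb E}_{s\in C}\ \mathrm{KL}(Z_m+s\,\|\,Z_{m+1}).$$
By Pinsker's inequality, the squared total variation distance between $Z_m+s$ and $Z_{m+1}$ is at most $1/32$ on average over $s$. Thus more than half of the shifts in $C$ have distance at most $1/4$, and in particular two distinct shifts $s,s'$ do. For $t=s-s'\ne0$, the distance between $Z_m$ and $Z_m+t$ is then at most $1/2$. Writing $p(x)=\mathbb E\,F(x+Z_m)$, we obtain
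$$|p(x+t)-p(x)|\le\tfrac12\qquad\text{for all }x\in\mathbb Z.\tag{1}$$

Now suppose the lemma fails, and let $\varepsilon=1/(8M)$. Then on every query, two independent uniform shifts from $C$ give different answers with probability at most $2\varepsilon$.

Fix $x$, and replace the summands of $Z_m$ by independent copies, one at a time. Conditioned on the other summands, each replacement compares the answers of two independent shifts to a single query. So it changes $F(x+Z_m)$ with probability at most $2\varepsilon$. The initial and final values are independent, and a union bound gives
$$2p(x)(1-p(x))\le2m\varepsilon\le\tfrac14 .$$
Consequently $p(x)\notin[\frac14,\frac34]$ for every $x$. Together with (1), this shows that the indicator of $p(x)>\frac34$ has period $t$. But $p(x)=0$ for all sufficiently small $x$, and $p(x)=1$ for all sufficiently large $x$, a contradiction. ∎

*Proof of Theorem 1.2.* Each query multiplies $|C|$ by at most $1-1/(8M)$. Hence only one shift remains after $O(M\log n)=O(\log^2n)$ queries. Only the queries $i\in[1..2n]$ can split $C$, so the best one is found in polynomial time. ∎

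Counting gives a lower bound of $\log_2(n+1)$ queries. We do not know whether $O(\log n)$ queries always suffice.

## References

[Aku98] T. Akutsu. On determining the congruence of point sets in $d$ dimensions. *Comput. Geom.*, 1998.

[AMWW88] H. Alt, K. Mehlhorn, H. Wagener, E. Welzl. Congruence, similarity, and symmetries of geometric objects. *Discrete Comput. Geom.*, 1988.

[AR16] V. Arvind, G. Rattan. The parameterized complexity of geometric graph isomorphism. *Algorithmica*, 2016.

[Atk87] M. D. Atkinson. An optimal algorithm for geometrical congruence. *J. Algorithms*, 1987.

[Ben83] M. Ben-Or. Lower bounds for algebraic computation trees. STOC 1983.

[BK02] P. Brass, C. Knauer. Testing the congruence of $d$-dimensional point sets. *Int. J. Comput. Geom. Appl.*, 2002.

[BKKS23] V. Braverman, R. Krauthgamer, A. Krishnan, S. Sapir. Lower bounds for pseudo-deterministic counting in a stream. ICALP 2023.

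[BMP21] A. Brodnik, A. Malnič, R. Požar. The simultaneous conjugacy problem in the symmetric group. *Math. Comp.*, 2021.

[But91] G. Butler. *Fundamental Algorithms for Permutation Groups*. Springer, 1991.

[CGK16] D. Chakraborty, E. Goldenberg, M. Koucký. Streaming algorithms for computing edit distance without exploiting suffix trees. arXiv, 2016.

[CK95] P. B. Callahan, S. R. Kosaraju. A decomposition of multidimensional point sets with applications to $k$-nearest-neighbors and $n$-body potential fields. *J. ACM*, 1995.

[CR62] C. W. Curtis, I. Reiner. *Representation Theory of Finite Groups and Associative Algebras*. Interscience, 1962.

[GGS23] O. Grossman, M. Gupta, M. Sellke. Tight space lower bound for pseudo-deterministic approximate counting. FOCS 2023.

[GKS19] E. Goldenberg, R. Krauthgamer, B. Saha. Sublinear algorithms for gap edit distance. FOCS 2019.

[KB79] R. Kannan, A. Bachem. Polynomial algorithms for computing the Smith and Hermite normal forms of an integer matrix. *SIAM J. Comput.*, 1979.

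[KR16] H. Kim, G. Rote. Congruence testing of point sets in 4-space. SoCG 2016.

[KV83] V. A. Kaimanovich, A. M. Vershik. Random walks on discrete groups: boundary and entropy. *Ann. Probab.*, 1983.

[Man76] G. Manacher. An application of pattern matching to a problem in geometrical complexity. *Inf. Process. Lett.*, 1976.

[Vis91] U. Vishkin. Deterministic sampling: a new technique for fast pattern matching. *SIAM J. Comput.*, 1991.

## A Missing Proofs from Section 3

**Proof of Lemma 3.4.** We run Dimino's enumeration of a group by cosets (see [But91]) inside $S$. Sort $S$, and look up every computed product in it. Each product will have both factors in $S$, so a failed lookup yields the required pair and we stop.

Maintain a group $H\subseteq S$ with generators $h_1,\dots,h_q$ such that $2^q\le|H|$. Initially $H=\{I\}$ and $q=0$. If $H=S$, we are done. Otherwise, choose $h_{q+1}\in S\setminus H$, mark the elements of $H$, and place $I$ in a queue.

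For each $\rho$ taken from the queue and each $j\le q+1$, compute $\rho'=\rho h_j$. If $\rho'$ is unmarked, compute and mark all the products $h\rho'$ with $h\in H$, and add $\rho'$ to the queue.

Suppose that no lookup fails. When the queue is empty, the marked set $H'$ is a finite union of right cosets of $H$. It contains $I$ and consists of products of generators. It is closed under right multiplication by every $h_j$, because $H\rho h_j=H\rho'$. Since it is finite, it is also closed under right multiplication by $h_j^{-1}$. Hence $H'=\langle h_1,\dots,h_{q+1}\rangle$ and $|H'|\ge2|H|$. Replace $H$ by $H'$ and repeat.

Since $q+1\le|H|$, this stage computes at most
$$(q+1)\frac{|H'|}{|H|}+|H'|\le2|H'|$$
products. By the same count, a stage that ends in a failed lookup computes $O(N)$ products. The orders of the groups at least double, so there are $O(N)$ lookups in total, each taking time $O(\log 2N)$. Choosing the new generators takes time $O(N)$ in each of at most $\log_2N$ stages. ∎

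**Proof of Lemma 3.6.** Let $S=\{h\in H:\|h-I\|<\frac12\}$. We first show that the elements of $S$ commute, following the classical argument of Bieberbach and Frobenius (see [CR62, §36]).

Suppose that $a\in S$ fails to commute with some element of $S$. Among all $c\in H$ that do not commute with $a$, choose one that minimizes $\|c-I\|$. Then $0<\|c-I\|<\frac12$. The commutator $w=aca^{-1}c^{-1}\in H$ satisfies
$$\|w-I\|=\|(a-I)(c-I)-(c-I)(a-I)\|\le2\|a-I\|\,\|c-I\|<\|c-I\| .$$
By minimality, $w$ commutes with $a$. Hence so does $cac^{-1}=(a^{-1}w)^{-1}$.

Let $P$ be the projection onto a complex eigenspace of $a$. Then $P$ is a polynomial in $a$, and $cPc^{-1}$ is a polynomial in $cac^{-1}$, so these two projections commute. Moreover,
$$\|cPc^{-1}-P\|=\|(c-I)P-P(c-I)\|\le2\|c-I\|<1 .$$
Claim 2.2 gives $cPc^{-1}=P$. This holds for every eigenspace, so $c$ commutes with $a$, a contradiction.

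Next, scan $H$ and greedily select a maximal subset $R$ whose mutual distances are at least $\frac12$. By the packing bound, $|R|\le(1+4\sqrt k)^{k^2}$, so the scan takes time $O(|H|)$. Every $h\in H$ is at distance less than $\frac12$ from some $\rho\in R$, which means that $\rho^{-1}h\in S$. Thus $H=RS$.

In one further scan, select from $S$ a basis of its linear span. This basis consists of at most $k^2$ commuting orthogonal matrices. By successively splitting their eigenspaces, we compute in $O(1)$ operations a unitary matrix $Q$ that diagonalizes all of them, and hence all of $S$. Real root finding suffices here: the eigenvalues of an orthogonal matrix $s$ have the form $\lambda\pm\mathrm i\sqrt{1-\lambda^2}$, where $\lambda$ is an eigenvalue of the symmetric matrix $(s+s^T)/2$.

Finally, list the subgroup $H_0=\{h\in H:Q^*hQ\text{ is diagonal}\}$, which contains $S$. The $j$-th diagonal entry of $Q^*hQ$ defines a homomorphism from $H_0$ to the unit circle. Its image is therefore the group of all $m_j$-th roots of unity, for some $m_j\le|H|$. Sorting the entries by argument yields $m_j$ and the required list. We conclude that
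$$H=RS\subseteq RH_0\subseteq R\cdot Q\,\mathbb D(m)\,Q^*. \qquad ∎$$
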